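\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\fam}{\mathcal{S}}
\newcommand{\link}{\mathcal{L}}
\newcommand{\matcharc}{\mathcal{MA}}
\newcommand{\moduli}{\mathcal{M}}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}
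\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{The genus three Torelli group is finitely presented}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Torelli group of a closed surface of genus three is finitely presented. As it is known not to be of type $\FP_3$, this determines its finiteness properties. The proof combines connectivity results for matching complexes of arcs on surfaces with circle-valued Morse theory on families of genus two translation surfaces.
\end{abstract}

\maketitle

\noindent
A group is of \emph{type} $\F_n$ if it has a classifying space with finitely many cells in each dimension up to $n$. Thus $\F_1$ means finitely generated and $\F_2$ means finitely presented. The mapping class group $\Mod_g$ of a closed oriented surface of genus $g$ is of type $\F_n$ for every $n$, and so is its quotient $\Sp_{2g}(\Z)$. The kernel of the quotient map, the \emph{Torelli group} $\I_g$, is much harder to understand. McCullough and Miller \cite{MM86} showed that $\I_2$ is not finitely generated, and Mess \cite{Mes92} showed that it is free. Johnson \cite{Joh83} proved that $\I_g$ is finitely generated for $g\ge3$. Whether it is finitely presented is a problem going back to Birman \cite[Problem~29]{Bir74}; see also \cite[Problem~2.9]{Kir97}.

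In genus three the evidence long pointed to a negative answer. The groups $H_3(\I_3)$ and $H_4(\I_3)$ are infinitely generated, by work of Johnson--Millson (see \cite{Mes92}) and Hain \cite{Hai02}, and partial results toward the same conclusion for $H_2(\I_3)$ were obtained in \cite{Gai21}. Following work of Minahan and Putman \cite{Min23,MP25}, Gaifullin \cite{Gai26a} proved that $H_k(\I_g)$ is finitely generated for $k\le g-2$, a range that stops at $k=1$ when $g=3$. Very recently he showed that $H_2(\I_3)$ is nevertheless finitely generated \cite{Gai26b}. We settle Birman's problem in genus three.

\begin{maintheorem}
The Torelli group $\I_3$ is finitely presented. Hence it is of type $\F_2$ but not of type $\FP_3$.
\end{maintheorem}

By the Birman exact sequence, the genus three Torelli groups with one puncture or one boundary component are finitely presented too. The proof does not produce an explicit presentation, and we do not treat higher genus here.

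The first step is algebraic. We show that it is enough to control the relations of $\I_3$ under the powers of one symplectic transvection at a time. This is modeled on \cite{Gai26a}, where central Dehn twists and bounded generation of $\Sp_{2g}(\Z)$ are used to study homology. For presentations one must also keep track of the relations in $\Sp_{2g}(\Z)$, which we do using the centrality of~$K_2$.

The rest of the proof is geometric. The complex of homologous curves used in \cite{Gai26a} is only a graph in genus three. We replace it by a two-dimensional part of the complex of cycles of Bestvina, Bux and Margalit \cite{BBM10}. To see that this part is simply connected we analyze descending links, as Bux, Fluch, Marschler, Witzel and Zaremsky did for the braided Thompson's groups \cite{BFMWZ16}, and the links turn out to be built from their \emph{matching complexes on surfaces}. The price of the larger complex is that some of its stabilizers have no useful central twist. These are handled by the following result, which may be of independent interest. For a nonseparating curve $b$, cutting along $b$ and capping off gives a map from the stabilizer $(\I_3)_b$ onto $\I_2$.

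\begin{theorem*}[Theorem~\ref{thm:stabilizer}]
For every finitely generated subgroup of $\I_2$, the inclusion of its preimage into $(\I_3)_b$ factors through a finitely presented group.
\end{theorem*}

In other words, although $(\I_3)_b$ is not even finitely generated, the infinitely many relations in the kernel of $(\I_3)_b\to\I_2$ follow from finitely many relations of $(\I_3)_b$. The reason is that the critical points responsible for these relations can be moved indefinitely by varying a translation structure on the genus two surface.

\medskip

In Section~\ref{sec:tame} we introduce ``tame'' extensions and prove the criterion for finite presentability. Section~\ref{sec:matching} contains two connectivity results for matching complexes, which are applied to the complex of cycles in Section~\ref{sec:cycles}. The stabilizer of a curve is studied in Section~\ref{sec:stabilizer}, and the pieces are put together in Section~\ref{sec:proof}. For standard facts about mapping class groups we refer to \cite{FM12}.

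\section{Tame extensions}\label{sec:tame}

\subsection{Tameness and group actions}

Let $H$ be a group with an epimorphism $\chi\colon H\to\Z$, and let $N=\ker\chi$. A \emph{group over $H$} is a group $P$ with a homomorphism $P\to H$. We write $\chi$ also for the composite $P\to\Z$, and $P^\circ$ for its kernel.

\begin{definition}[Tameness]
A group $P$ over $H$ is \emph{small} if $P^\circ\to N$ factors through a finitely presented group. It is \emph{tame} if, for every homomorphism $P_0\to P$ with $P_0$ finitely presented, the composite $P_0\to H$ factors through a small group over $H$. It is \emph{fibered} if $\chi(P)=\Z$ and $P^\circ$ is finitely generated, and \emph{locally fibered} if it is a directed union of fibered subgroups.
\end{definition}

Every group is a filtered colimit of finitely presented groups, and a homomorphism from a finitely presented group to a filtered colimit factors through one of the terms. This gives the following.

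\begin{observation}\label{obs:tame}
Small groups, subgroups of tame groups and filtered colimits of tame groups are tame. If $P$ has a central element $T$ with $\chi(T)=1$, then $P=P^\circ\times\langle T\rangle$ is both tame and locally fibered.
\end{observation}

\begin{lemma}[Commuting lifts]\label{lem:commuting}
Let $P$ be a group over $H$ that acts on a connected graph. Suppose there are elements $T_v\in P$, one for each vertex $v$, such that $\chi(T_v)=1$, $T_{hv}=hT_vh^{-1}$ for $h\in P$, and $T_v$ commutes with $T_w$ whenever $v$ and $w$ are adjacent. Then $P$ is locally fibered.
\end{lemma}

\begin{proof}
Fix a vertex $o$ and finitely many elements $n\in P^\circ$. For each of them choose a path from $o$ to $n^{-1}o$. Let $K$ be generated by the elements $n$ and the elements $T_vT_w^{-1}=T_w^{-1}T_v$, for consecutive vertices $v,w$ of these paths. It suffices to show that $T_o$ normalizes $K$.

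For every $v$ on one of the paths we have $T_o\in KT_v\cap T_vK$. Since $T_vT_w^{-1}$ commutes with $T_v$, its conjugates by $T_o^{\pm1}$ lie in $K$. For $v=n^{-1}o$ we have $T_on=nT_v$, so $T_onT_o^{-1}=nT_vT_o^{-1}$ and $T_o^{-1}nT_o=nT_v^{-1}T_o$ also lie in $K$.
\end{proof}

In the next lemma the edge homomorphisms of a graph of groups need not be injective. The fundamental group is defined by the usual presentation.

\begin{lemma}[Graphs of groups]\label{lem:graphs}
Let $P$ be a group over $H$ that is the fundamental group of a connected graph of groups with at least one edge. If the vertex groups are tame and the edge groups are locally fibered, then $P$ is tame.
\end{lemma}

\begin{proof}
A fibered group $K\rtimes\langle T\rangle$ is a filtered colimit of finitely presented fibered groups: take $T$ and finitely many generators $k$ of $K$, relations expressing each $T^{\pm1}kT^{\mp1}$ in the generators of $K$, and finitely many further relations. A homomorphism from a finitely presented group to $P$ involves only finitely many generators and relations of $P$. It therefore factors through the fundamental group of a finite connected graph of finitely presented groups, whose edge groups are fibered and whose vertex groups map to the given ones. By tameness we can replace these vertex groups by small groups over $H$. Call the resulting fundamental group $P'$.

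As $\chi$ is onto on all vertex and edge groups, $(P')^\circ$ is the fundamental group of a graph of groups with the same underlying graph, whose groups are the kernels of $\chi$. To see this, pass to the infinite cyclic cover of a graph of spaces. The map from each vertex kernel to $N$ factors through a finitely presented group. Substitute these groups for the vertex kernels. The edge kernels are finitely generated, so the new fundamental group is finitely presented, and $(P')^\circ\to N$ factors through it. Hence $P'$ is small.
\end{proof}

\begin{proposition}[Tameness from an action]\label{prop:action}
Let $H$ act cellularly, without inverting edges, on a simply connected $2$-complex $Y$ that is not a point. Suppose that vertex stabilizers are tame, that edge stabilizers are locally fibered, and that the boundary of each $2$-cell is fixed pointwise by some $T\in H$ with $\chi(T)=1$. Then $H$ is tame.
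\end{proposition}

\begin{proof}
Let $\Pi$ be the group of all lifts of elements of $H$ to the universal cover of $Y^{(1)}$. By Bass--Serre theory and Lemma~\ref{lem:graphs}, $\Pi$ is tame. The kernel of $\Pi\to H$ is $\pi_1(Y^{(1)})$, which is normally generated by the boundary loops $r$ of the $2$-cells. The element $T$ belonging to a $2$-cell has a lift $\widetilde T\in\Pi$ that fixes the lifted boundary loop pointwise, and so commutes with $r$. Thus $H$ is obtained from $\Pi$ by attaching, for each $2$-cell, an edge with group $\Z^2$ and a terminal vertex with group $\Z$. Here $\Z^2$ maps onto $\langle r,\widetilde T\rangle$ on one side, and the generator corresponding to $r$ is killed on the other. Apply Lemma~\ref{lem:graphs} again.
\end{proof}

\subsection{A criterion for finite presentability}

Let $Q=\Sp_{2g}(\Z)$ with $g\ge3$. For $x\in\Z^{2g}$ let $t_x$ be the transvection $z\mapsto z+\langle x,z\rangle x$.

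\begin{theorem}[Criterion]\label{thm:criterion}
Let $1\to N\to G\to Q\to1$ be exact, with $G$ finitely presented and $N$ finitely generated. Suppose that for every primitive $x$ the preimage $H_x$ of $\langle t_x\rangle\cong\Z$ is tame, as a group over itself. Then $N$ is finitely presented.
\end{theorem}

Write $x_\gamma(n)$ for the elementary root elements of the symplectic group. We use three known results.
\begin{enumerate}
\item[(A)] There is an $m$ such that every element of $Q$ is a product of at most $m$ elements $x_\gamma(n)$ \cite{Tav91}.
\item[(B)] For every commutative ring $\Lambda$, the kernel of the map from the Steinberg group $\St(\mathsf{C}_g,\Lambda)$ to $\Sp_{2g}(\Lambda)$ is central \cite{Lav15}.
\item[(C)] The fiber product of two epimorphisms from finitely presented groups onto a group of type $\F_3$ is finitely presented, provided one of the kernels is finitely generated \cite{BHMS13}. The group $Q$ is of type $\F_3$ \cite{BS73}.
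\end{enumerate}

Write $N=F/R$ with $F$ free of finite rank. Call a subset of $R$ \emph{bounded} if it lies in the normal closure of a finite subset of $R$. We must show that $R$ is bounded.

An endomorphism $\tau$ of $F$ \emph{lies over} $q\in Q$ if it induces on $N$ conjugation by some preimage of $q$. For a normal subgroup $L\le R$ of $F$, write $\sigma\equiv\sigma'\bmod L$ if the maps $F\to F/L$ induced by the endomorphisms $\sigma$ and $\sigma'$ differ by an inner automorphism of $F/L$. This is an equivalence relation. If $\sigma\equiv\sigma'\bmod L$, then
\begin{itemize}
\item $\sigma\tau\equiv\sigma'\tau\bmod L$,
\item $\tau\sigma\equiv\tau\sigma'$ modulo the normal closure of $\tau(L)$, and
\item $\sigma(r)\in L$ if and only if $\sigma'(r)\in L$.
\end{itemize}
Two endomorphisms over the same element of $Q$ are congruent modulo some bounded $L$, because $F$ has finite rank.

\begin{lemma}[Powers]\label{lem:powers}
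Under the hypotheses of Theorem~\ref{thm:criterion}, let $\tau$ lie over $q=x_\gamma(\pm1)$ and let $L$ be bounded. Then $\bigcup_{n\ge0}\tau^n(L)$ is bounded.
\end{lemma}

\begin{proof}
We first prove the statement for $q=t_x^{\pm1}$ with $x$ primitive. We may assume $L$ is finite. Let $P_0$ be generated by a basis of $F$ and a letter $T$, subject to the relations $L$ and $TfT^{-1}=\tau(f)$ for $f$ in the basis. Then $P_0$ maps to $H_x$, and every $\tau^n(L)$ is trivial in $P_0$. By tameness, $P_0^\circ\to N$ factors through a finitely presented group $\widetilde N$. The map $\widetilde N\to N$ lifts to $F/L'$ for some bounded normal subgroup $L'$. After enlarging $L'$, the composite $F\to P_0^\circ\to\widetilde N\to F/L'$ is the natural projection. Hence $\tau^n(L)\subseteq L'$ for all $n$.

Next suppose the statement holds for commuting elements $q_1$ and $q_2$, and let $q=q_1q_2$. Choose $\tau_i$ over $q_i$ and a bounded normal subgroup $L_0\supseteq L$ with $\tau\equiv\tau_1\tau_2\equiv\tau_2\tau_1\bmod L_0$. The normal closure $L_1$ of all the $\tau_1^i\tau_2^j(L_0)$ is bounded. Replacing $\tau$ by $\tau_1\tau_2$ and moving $\tau_1$ to the left one step at a time, we get $\tau_1^k\tau_2^k\tau\equiv\tau_1^{k+1}\tau_2^{k+1}\bmod L_1$. Thus $\tau^n\equiv\tau_1^n\tau_2^n\bmod L_1$, and $\tau^n(L)\subseteq L_1$.

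Finally, for a long root $x_\gamma(\pm1)$ has the form $t_a^{\pm1}$, and for a short root it has the form $t_{a+b}t_a^{-1}t_b^{-1}$, with $a$, $b$, $a+b$ primitive and $\langle a,b\rangle=0$.
\end{proof}

Take letters $s_\gamma^{\pm1}$ standing for $x_\gamma(\pm1)$, and consider words in these letters, not necessarily reduced. A \emph{syllable} is a word $s_\gamma^n$ with $n\in\Z$. A word is \emph{null} if it represents $1\in Q$. Fix a finite set of null words, called \emph{relators}, which includes all $s_\gamma^{\pm1}s_\gamma^{\mp1}$ and presents $Q$ as a monoid. A \emph{move of depth $D$} inserts or deletes a relator at a place that is preceded by at most $D$ syllables. Write $w\approx_Dw'$ if $w$ and $w'$ are related by a finite sequence of such moves. No bound is imposed on the number of moves.

\begin{lemma}[Bounded centrality]\label{lem:central}
For every $k$ there is a $D$ such that $sc\approx_Dcs$ for all letters $s$ and all null words $c$ with at most $k$ syllables.
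\end{lemma}

\begin{proof}
Consider sequences $(w_i)_{i\in\N}$ of words with a bounded number of syllables. Identify two of them if $w_i\approx_Dw_i'$ for all $i$, with $D$ independent of $i$. The classes form a group $W$ under concatenation. A constant sequence of null words is trivial in $W$. For $n$ in the ring $\Lambda=\Z^\N$ we have an element $s_\gamma^n\in W$, and $n\mapsto s_\gamma^n$ is a homomorphism.

We will use the following induction principle. Let $w(n,u)$ be words with a bounded number of syllables, indexed by $n\in\Z$ and by $u$ in a countable set. Suppose $w(n+1,u)=w(n,u)$ holds in $W$ whenever sequences are substituted for $n$ and $u$. Then so does $w(n,u)=w(0,u)$. Indeed, substituting a sequence that lists all pairs $(n,u)$ yields a single $D$ with $w(n+1,u)\approx_Dw(n,u)$ for all $n$ and $u$, and $\approx_D$ is transitive.

We claim that the $s_\gamma^n$ satisfy the Steinberg relations. Each of these involves only roots from one positive system. List its roots $\gamma_1,\gamma_2,\dots$ by increasing height, and put $U_j=\prod_{i\ge j}x_{\gamma_i}(\Lambda)\le\Sp_{2g}(\Lambda)$. Define $\iota\colon U_1\to W$ by $\iota(\prod x_{\gamma_i}(n_i))=\prod s_{\gamma_i}^{n_i}$. It suffices to show, by downward induction on $j$, that $\iota$ is a homomorphism on $U_j$.

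Suppose this holds for $U_j$. Put $s=s_{\gamma_{j-1}}$, and for $n\in\Lambda$ let $\vartheta^n$ be conjugation by $x_{\gamma_{j-1}}(n)$, an automorphism of $U_j$. For $\gamma=\gamma_i$ with $i\ge j$ consider
\[
w(n)=s\,s_\gamma^n\,s^{-1}\cdot\iota\bigl(\vartheta(x_\gamma(n))\bigr)^{-1}.
\]
The constant sequence $w(1)$ is trivial. As $\iota$ is a homomorphism on $U_j$, it follows that $w(n+1)=w(n)$, so $w(n)=1$. Hence $s\,\iota(u)\,s^{-1}=\iota(\vartheta(u))$ for all $u\in U_j$. This in turn shows that $w'(n,u)=s^n\iota(\vartheta^{-n}(u))s^{-n}$ satisfies $w'(n+1,u)=w'(n,u)$, so $w'(n,u)=\iota(u)$. Since $U_{j-1}=U_j\rtimes x_{\gamma_{j-1}}(\Lambda)$, the claim follows.

We thus have a homomorphism $\St(\mathsf{C}_g,\Lambda)\to W$. Let $(c_i)$ list all null words with at most $k$ syllables. After inserting empty syllables, all the $c_i$ follow the same pattern of roots. So $(c_i)$ is the image of an element of $\St(\mathsf{C}_g,\Lambda)$ that is trivial in $\Sp_{2g}(\Lambda)$. By (B) it commutes in $W$ with each constant sequence $s$, which is the assertion.
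\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Choose a preimage in $G$ of each $x_\gamma(1)$, and endomorphisms $\tau_s$ of $F$, for $s=s_\gamma^{\pm1}$, inducing conjugation by this preimage and its inverse. For a word $w=s_1\cdots s_k$ put $\tau_w=\tau_{s_1}\cdots\tau_{s_k}$. We write $w\equiv w'$ for $\tau_w\equiv\tau_{w'}$.

Let $F'$ be the free group on the $s_\gamma$. The fiber product of $G$ and $F'$ over $Q$ is $N\rtimes F'$, and it is finitely presented by (C). So it is defined by the relations $sfs^{-1}=\tau_s(f)$, for $s$ a letter and $f$ in a basis of $F$, together with a finite subset of $R$. Let $R_0$ be a bounded normal subgroup that contains this subset, and is so large that $\tau_s\tau_{s^{-1}}$ induces the projection $F\to F/R_0$ for each letter $s$, and $\tau_\rho\equiv\id\bmod R_0$ for each relator $\rho$. Let $R_j$ be the normal closure of all $\tau_w(R_0)$ with $w$ of length $|w|\le j$. Each $R_j$ is bounded, and $\tau_u(R_j)\subseteq R_{j+|u|}$. The group $F'$ acts on $F/\bigcup_jR_j$, and the semidirect product satisfies our finite presentation of $N\rtimes F'$. Hence $\bigcup_jR_j=R$. It is now enough to show that $R_{\ell+1}=R_\ell$ for all large $\ell$.

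By (A) we can choose for each $q\in Q$ a word $\nu(q)$ with at most $m$ syllables representing it, with $\nu(1)$ empty. Let $D\ge2m+1$ satisfy Lemma~\ref{lem:central} for null words with $2m+1$ syllables. By Lemma~\ref{lem:powers} there is a $\lambda$ such that $\tau_u(R_0)\subseteq R_\lambda$ whenever $u$ has at most $D$ syllables. Consequently
\begin{equation}\label{eq:moves}
w\approx_Dw'\quad\text{implies}\quad uw\equiv uw'\bmod R_{|u|+\lambda}\quad\text{for every word }u.
\end{equation}
There are only finitely many null words $c(q,s)=\nu(q)\,s\,\nu(qs)^{-1}$ with $s$ a letter and $q$ of word length at most $\lambda$. Let $\ell\ge\lambda$ be so large that $\tau_c\equiv\id\bmod R_\ell$ for each such word $c$.

Consider a word $w=us_0\cdots s_\lambda$ of length $\ell+1$, so that $|u|+\lambda=\ell$. All congruences below are modulo $R_\ell$. If $c$ is one of our finitely many null words, we can move it to the left through $u$ one letter at a time, using Lemma~\ref{lem:central} and \eqref{eq:moves}. This gives $uc\equiv cu\equiv u$. Let $q_i\in Q$ be represented by $s_0\cdots s_{i-1}$. By \eqref{eq:moves} again,
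\[
u\,\nu(q_i)\,s_i\equiv u\,c(q_i,s_i)\,\nu(q_{i+1})\equiv u\,\nu(q_{i+1})\qquad(0\le i\le\lambda).
\]
Therefore $w\equiv u\,\nu(q_{\lambda+1})$. Since $\tau_u\tau_{\nu(q_{\lambda+1})}(R_0)\subseteq\tau_u(R_\lambda)\subseteq R_\ell$, we conclude that $\tau_w(R_0)\subseteq R_\ell$.
\end{proof}

\section{Matching complexes on surfaces}\label{sec:matching}

Let $\Gamma$ be a graph whose nodes are marked points on a surface. Following \cite{BFMWZ16}, the \emph{matching complex} $\matcharc(\Gamma)$ has as vertices the isotopy classes of arcs that join the two ends of an edge of $\Gamma$ and avoid the other marked points. Arcs span a simplex if they can be made pairwise disjoint, endpoints included. We need two cases of low complexity, which lie outside the connectivity ranges of \cite{BFMWZ16}.

\begin{lemma}[Two edges on a torus]\label{lem:torus}
If $\Gamma$ consists of two disjoint edges and the surface is a torus, then $\matcharc(\Gamma)$ is connected.
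\end{lemma}

\begin{proof}
Let $\alpha$ and $\beta$ be disjoint arcs forming an edge of $\matcharc(\Gamma)$. The pure mapping class group of the torus with its four marked points is transitive on edges, and every vertex lies on an edge. So it suffices to show that this group equals the subgroup $G'$ generated by the stabilizers of $\alpha$ and $\beta$.

Let $p$ be an endpoint of $\beta$. After forgetting $p$, the stabilizer of $\beta$ maps onto the whole pure mapping class group. By the Birman exact sequence it remains to show that $G'$ contains every push of $p$ along a loop. It contains the pushes along loops that avoid $\alpha$. These loops generate the fundamental group together with any one loop that crosses $\alpha$ exactly once.

Choose nonseparating simple loops $\gamma$ and $\gamma'$ at $p$, both meeting $\beta$ only in $p$, such that $\gamma$ crosses $\alpha$ once and $\gamma'$ avoids $\alpha$. Cutting along either loop gives an annulus with $\beta$ attached to one side and the endpoints of $\alpha$ in its interior. So an element of the stabilizer of $\beta$ takes $\gamma'$ to $\gamma^{\pm1}$, and the push along $\gamma$ lies in $G'$.
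\end{proof}

Now take a sphere with six marked points, divided into a set $I$ of three \emph{inputs} and a set $O$ of three \emph{outputs}. Call a curve \emph{polar} if on one of its sides the inputs outnumber the outputs by at least two. Thus a polar curve surrounds exactly two inputs, or exactly two outputs, or separates $I$ from $O$. Let $\link$ be the full subcomplex of the curve complex spanned by the polar curves. It is the graph $\matcharc(K_3\sqcup K_3)$ with a cone attached for each curve separating $I$ from $O$.

\begin{proposition}[Six points on a sphere]\label{prop:sphere}
The complex $\link$ is simply connected.
\end{proposition}

\begin{proof}
Let $\moduli$ be the moduli space of six labeled points $z_j$ on $\mathbb{P}^1$, a smooth variety of dimension three, and let $\overline\moduli$ be its Deligne--Mumford compactification. The boundary divisors correspond to partitions of the points into two sets of size at least two. Let $\Delta$ be the union of the divisors that arise by pinching a polar curve.

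For each bijection $\rho\colon I\to O$ define
\[
\varphi_\rho=\frac{\prod_{i\in I,\ o\in O,\ o\ne\rho(i)}(z_i-z_o)}{\prod_{i<i'\in I}(z_i-z_{i'})\ \prod_{o<o'\in O}(z_o-z_{o'})}.
\]
Every point occurs twice in the numerator and twice in the denominator, so $\varphi_\rho$ is a nowhere vanishing function on $\moduli$. Its order along the divisor where a set $A$ of points collides is the number of factors involving only points of $A$, with those in the denominator counted negatively. Writing $I=\{i,i',i''\}$, this order is
\begin{itemize}
\item negative along each component of $\Delta$;
\item $0$ or $1$ for $A=\{i,o\}$, and $0$ exactly when $\rho(i)=o$;
\item $0$ or $1$ for $A=\{i,i',o\}$, and $0$ exactly when $\rho(i'')\ne o$.
\end{itemize}
So all the $\varphi_\rho$ are regular on $\overline\moduli\setminus\Delta$.

We claim that near any point of $\Delta$ some $|\varphi_\rho|$ tends to infinity. It is enough to find $\rho$ such that $\varphi_\rho$ has order $0$ along all non-polar divisors through the point. No non-polar divisor meets the divisor $A=I$. By symmetry the remaining case is a point on the divisor $A=\{i,i'\}$. The non-polar divisors through it are at most one of the form $\{i'',o\}$ and at most one of the form $\{i,i',o'\}$, and if both occur then $o\ne o'$. So we can choose $\rho$ with $\rho(i'')=o$ and $\rho(i'')\ne o'$, proving the claim.

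The product $\psi=\prod_\rho\varphi_\rho$ vanishes along every non-polar divisor. Let $g_1,g_2,g_3$ be cross-ratios that serve as coordinates on $\moduli$, and take $k$ so large that each $\psi^kg_j$ is regular on $\overline\moduli\setminus\Delta$. The nine functions $\varphi_\rho$ and $\psi^kg_j$ define an injective algebraic map $\pi\colon\moduli\to\C^9\subset\mathbb{P}^9$. A sequence in $\moduli$ approaches $\Delta$ if and only if $|\pi|$ tends to infinity along it.

We now use the Lefschetz theorem of \cite[Part~II, \S1.2]{GM88}. For an algebraic map with finite fibers from a smooth connected $n$-dimensional variety to projective space, it says that the inclusion of the preimage of a small neighborhood of any hyperplane is an isomorphism on $\pi_i$ for $i<n-1$. Apply it to the hyperplane at infinity. For large $r$, the set $\{|\pi|>r\}$ is then connected and has the same fundamental group as $\moduli$. So its preimage $V_r$ in Teichm\"uller space is simply connected.

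Let $N_\varepsilon$ be the subset of Teichm\"uller space where some polar curve has hyperbolic length less than $\varepsilon$. It is covered by the sets where a given polar curve is that short. For small $\varepsilon$, the collar lemma and Fenchel--Nielsen coordinates show that this cover has nerve $\link$ and that all its nonempty intersections are contractible. Hence $N_\varepsilon\simeq\link$, and the inclusions $N_{\varepsilon'}\subseteq N_\varepsilon$ are homotopy equivalences. A sequence in $\moduli$ approaches $\Delta$ exactly when the length of its shortest polar curve tends to zero. So we can arrange that $N_{\varepsilon'}\subseteq V_r\subseteq N_\varepsilon$ with $r$ large, and the result follows.
\end{proof}

\section{Descending links in the complex of cycles}\label{sec:cycles}

From now on $S$ is a closed oriented surface of genus three and $x\in H_1(S)$ is a primitive class. Curves are oriented and taken up to isotopy, and the curves of a multicurve are pairwise non-parallel.

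For a multicurve $M$, let $P_M$ be the set of nonnegative real weights $(w_c)_{c\in M}$ with $\sum w_c[c]=x$. Suppose $P_M$ is compact and has a point with all weights positive. Then $P_M$ is a polytope whose faces come from sub-multicurves of $M$, and whose dimension is one less than the number of components of $S\setminus M$. These polytopes are the cells of the \emph{complex of cycles} $X$. It is contractible \cite{BBM10,HM12}. We denote a cell by its multicurve.

The \emph{rank} of a cell is the rank of the span of its homology classes. It equals the first Betti number of the dual graph, and also $3$ minus the total genus of $S\setminus M$. Let $X^{\le2}$ be the subcomplex of cells of rank at most two.

As in \cite{HM12} we use the total \emph{weight} $w=\sum w_c$ as a height function. It is affine on cells and takes positive integer values on vertices. Call a cell \emph{flat} if $w$ is constant on it. Every cell has a \emph{top face}, the flat face on which $w$ is maximal.

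For a component $U$ of $S\setminus M$, call a boundary circle an \emph{input} if $U$ lies on its left and an \emph{output} otherwise. The \emph{flux} of $U$ is the number of inputs minus the number of outputs. One moves within $P_M$ by adding multiples of the boundaries $\partial U$, and adding $\partial U$ changes $w$ by the flux of $U$. So a cell is flat if and only if all fluxes vanish. In that case each component has an even number of boundary circles, hence Euler characteristic at most $-2$. Since $S$ has Euler characteristic $-4$, \emph{flat cells are vertices or edges}.

\begin{lemma}\label{lem:top}
If the top face of a cell has rank at most two, then so does the cell.
\end{lemma}

\begin{proof}
Let $v$ be a vertex of the top face. Each curve of the cell occurs in some edge of the cell at $v$, so it suffices to look at these edges. The flat ones lie in the top face. Any other one is descending. It is obtained from $v$ by adding $n\ge1$ curves that cut $S\setminus v$ into two parts, and these curves are all outputs of the same part $U$. Moving away from $v$ subtracts a multiple of $\partial U$, so $U$ has positive flux. As $v$ has at most two curves, this forces $v=\{a,b\}$ and $n=1$, with $U$ having inputs $a$ and $b$ and no output other than the new curve. The class of the new curve is thus $[a]+[b]$.
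\end{proof}

\begin{proposition}[The rank two part]\label{prop:rank2}
The complex $X^{\le2}$ is simply connected.
\end{proposition}

\begin{proof}
We work with face posets and build up from $X^{\le2}$ to $X$. By Lemma~\ref{lem:top}, the missing cells are those whose top face $\sigma$ has rank three. We go through these flat cells $\sigma$ in order of increasing weight, with vertices before edges at each weight.

For a given $\sigma$, first add the cells $\tau>\sigma$ with top face $\sigma$, in order of increasing dimension. The link of such a $\tau$, at the time it is added, consists of all its proper faces except $\sigma$. This is a sphere with an open vertex star removed, and is contractible. Then add $\sigma$ itself. Its link is the join of $\partial\sigma$ with the \emph{descending link}, the poset of the cells $\tau$ just added. We will show that this join is simply connected. Then no step changes $\pi_0$ or $\pi_1$, and the claim follows from the contractibility of $X$.

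As $\sigma$ has rank three, the components of $S\setminus\sigma$ are planar, and they have flux zero. A cell $\tau>\sigma$ is obtained by adding curves $e_1,\dots,e_k$, each separating one of these components. Let $\phi_j$ be the number of inputs minus the number of outputs, among the original boundary circles, on the right side of $e_j$. On $P_\tau$ we have
\[
w=w(\sigma)+\sum_j(1-\phi_j)\,w_{e_j}.
\]
So $\tau$ has top face $\sigma$ if and only if every $\phi_j\ge2$. Conversely, any system of disjoint curves with all $\phi_j\ge2$ defines a cell, since the formula shows that $w$ is bounded on $P_\tau$.

If $\sigma$ is a vertex, then $S\setminus\sigma$ is a sphere with three inputs and three outputs. The descending link is $\link$, which is simply connected by Proposition~\ref{prop:sphere}. If $\sigma$ is an edge, then $S\setminus\sigma$ consists of two spheres, each with two inputs and two outputs. The descending link is a join of two nonempty discrete sets. It is therefore connected, and its join with $\partial\sigma=S^0$ is simply connected.
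\end{proof}

The cells of $X^{\le2}$ are easy to list. Compactness of $P_M$ means that no sub-multicurve bounds a subsurface with its boundary orientation. So the dual graph has no separating edge, and no sink or source. Moreover each bivalent node has positive genus. In rank one the graph is therefore a circle with at most two nodes. In rank two it is a figure eight or a theta graph, with at most one bivalent node.

\begin{observation}[Cells]\label{obs:cells}
The complex $X^{\le2}$ has the following cells.
\begin{enumerate}
\item Vertices $\{c\}$ and edges $\{c,c'\}$, where $[c]=[c']=x$.
\item Vertices $\{a,b\}$, where $x=p[a]+q[b]$ for positive integers $p$ and $q$.
\item Edges $\{a,a',b\}$ joining $\{a,b\}$ to $\{a',b\}$, where $a$, $a'$ and the two sides of $b$ bound a four-holed sphere.
\item Edges and $2$-cells that contain curves $a$, $b$, $e$ with $[e]=[a]+[b]$ and $x=p[a]+q[b]$ for integers $p$ and $q$.
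\end{enumerate}
\end{observation}

\section{The stabilizer of a curve}\label{sec:stabilizer}

Let $S'$ be a closed surface of genus two with marked points $p_+$ and $p_-$. Let $\G$ be the group of mapping classes that fix both points and act trivially on $H_1(S')$. The Birman exact sequence reads
\[
1\to PB\to\G\to\I_2\to1,
\]
where $PB$ is the pure braid group of $S'$ on two strands. For an arc $\gamma$ from $p_-$ to $p_+$, the formula $\alpha(h)=[h(\gamma)-\gamma]$ defines a homomorphism $\alpha\colon\G\to H_1(S')$. It does not depend on $\gamma$, it is onto on $PB$, and it is equivariant under conjugation by mapping classes fixing $p_\pm$. Put $\K=\ker\alpha$. For a homomorphism $\Phi\to\I_2$, let $\G_\Phi$ be the pullback extension of $\Phi$ by $PB$, and let $\K_\Phi$ be the kernel of $\alpha$ on $\G_\Phi$.

We obtain $S'$ from $S$ by cutting along a nonseparating curve $b$ and collapsing the two boundary circles to $p_\pm$. This identifies $(\I_3)_b$ with $\K$. Indeed, the stabilizer of $b$ in $\Mod_3$ is an extension of the pure mapping class group of $(S',\{p_\pm\})$ by the twists $\langle T_b\rangle$, and $H_1(S',\{p_\pm\})=H_1(S)/\langle[b]\rangle$. A symplectic map that is trivial on this quotient is a power of $t_{[b]}$, so each element of $\K$ has exactly one lift in $\I_3$.

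\begin{theorem}[Stabilizers]\label{thm:stabilizer}
For every finitely generated subgroup $\Phi\le\I_2$, the inclusion $\K_\Phi\to\K$ factors through a finitely presented group.
\end{theorem}

We will deduce this from a statement about one character at a time.

\begin{proposition}\label{prop:character}
Let $y\in H^1(S';\Z)$ be primitive.
\begin{enumerate}
\item The kernel of $y\circ\alpha$ on $PB$ is finitely generated.
\item There is a finitely presented group $\Psi$ with a map to $\I_2$ such that the kernel of $y\circ\alpha$ on $\G_\Psi$ is finitely presented.
\end{enumerate}
\end{proposition}

\subsection{From one character to all characters}

We use the Bieri--Neumann--Strebel--Renz invariants $\Sigma^1(E)\supseteq\Sigma^2(E)$ of a finitely presented group $E$. They are open subsets of the sphere of nonzero characters $E\to\R$ up to positive scaling. For $n\le2$, the kernel of a map from $E$ to an abelian group is of type $\F_n$ if and only if every nonzero character vanishing on it lies in $\Sigma^n(E)$ \cite{BNS87,BR88,Ren88}.

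We also need a theorem of Meinert \cite{Mei97}. Suppose $E$ acts cocompactly on a simply connected $2$-complex. If a character is nonzero on every cell stabilizer, restricts into $\Sigma^2$ of each vertex stabilizer and restricts into $\Sigma^1$ of each edge stabilizer, then it lies in $\Sigma^2(E)$.

The idea of combining openness with an arithmetic group of symmetries comes from \cite{EH18,CEP22}.

\begin{proof}[Proof of Theorem~\ref{thm:stabilizer}, assuming Proposition~\ref{prop:character}]
Let $\xi\in H^1(S';\R)$ be nonzero, and choose a primitive $y$ that pairs nontrivially with $\xi$. Let $\Psi$ be as in the proposition. All classes in some neighborhood of the rays through $\pm y$ define characters in $\Sigma^1(PB)$ and in $\Sigma^2(\G_\Psi)$. A high power of the transvection along $y$ moves $\xi$ into this neighborhood. Conjugating by a mapping class that induces this power, we find that $\xi\circ\alpha\in\Sigma^1(PB)$, and that $\xi\circ\alpha\in\Sigma^2(\G_{\Psi'})$ for a conjugate $\Psi'\to\I_2$ of $\Psi\to\I_2$. By openness and compactness there are finitely presented groups $\Psi_1,\dots,\Psi_k$ mapping to $\I_2$ such that each $\xi\circ\alpha$ lies in some $\Sigma^2(\G_{\Psi_i})$.

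The group $\Phi$ is free \cite{Mes92}, so $\Theta=\Phi*\Psi_1*\cdots*\Psi_k$ is finitely presented. Fix $i$. Take the universal cover of a wedge of finite presentation complexes for the free factors, and collapse each copy of the universal cover belonging to $\Psi_i$ to a point. This gives a simply connected $2$-complex on which $\G_\Theta$ acts cocompactly. Vertex stabilizers are conjugate to $\G_{\Psi_i}$, and all other cell stabilizers equal $PB$. By Meinert's theorem, $\xi\circ\alpha\in\Sigma^2(\G_\Theta)$ for every nonzero $\xi$. So $\K_\Theta$ is finitely presented, and $\K_\Phi\to\K$ factors through it.
\end{proof}

\subsection{A family of translation surfaces}

Fix a primitive $y$ for the rest of the section. Let $\T$ be the quotient of the Teichm\"uller space of $S'$ by $\I_2$. It is an aspherical manifold with fundamental group $\I_2$, and it carries a universal family of Riemann surfaces. Each $C\in\T$ has a unique holomorphic $1$-form $\omega$ with $[\im\omega]=y$. This makes $C$ a translation surface, and identifies $\T$ with the space of homologically marked translation surfaces satisfying this condition. Let $\T^\circ$ be the open set where $\omega$ has two simple zeros $z_1$ and $z_2$, and put
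\[
\theta=\im\int_{z_1}^{z_2}\omega.
\]
This function on $\T^\circ$ is defined locally, up to sign and up to adding an integer. Period coordinates show that it is a submersion. Call a smooth path in $\T^\circ$ \emph{transverse} if the derivative of $\theta$ along it never vanishes.

\begin{lemma}[Recurrence]\label{lem:recurrence}
Every transverse path extends to a transverse ray $[0,\infty)\to\T^\circ$ that is eventually periodic.
\end{lemma}

\begin{proof}
Suppose $\theta(C)\notin\Z$. The horizontal leaves of $C$ are the level curves of the map $\im\int\omega\colon C\to\R/\Z$, and the two zeros lie on different levels. So each zero lies on a figure eight, and the rest of $C$ consists of three horizontal cylinders. Their core curves have nonzero periods and hence do not separate. We can number them so that $[c_3]=[c_1]+[c_2]$. The cylinders have heights $p-t$, $q-t$ and $t$, where $p$ and $q$ are the coprime positive integers such that $y$ is dual to $p[c_1]+q[c_2]$. Note that $\theta=\pm t$ modulo $\Z$.

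Keep the three curves fixed, and vary the circumferences, the twists and the parameter $t\in(0,\min(p,q))$. This sweeps out a subset of $\T^\circ$, which we call a \emph{chamber} of type $\{p,q\}$. The level sets of $t$ in a chamber are connected. So a transverse path in a chamber can be steered, transversely, onto any other transverse path that runs through the chamber in the same direction.

Take the flat tori $\C/\langle1,ip\rangle$ and $\C/\langle1,iq\rangle$, slit both along the segment from $0$ to $\rho=\frac12+it$, and reglue crosswise. As $t$ varies this is a transverse path. For $0<t<\min(p,q)$ the cylinders have heights $p-t$, $q-t$ and $t$. So, with a suitable marking, the path runs through any given chamber of type $\{p,q\}$. We inspect it at the two ends.
\begin{enumerate}
\item[(a)] Replacing $\rho$ by $-\rho$ does not change the point of $\T$, and for small $t>0$ the slits $\pm\frac12+it$ give points of the same chamber. So at $t=0$ the path leaves the chamber through its lower end and re-enters it there.
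\item[(b)] If $p<q$ and $t$ is slightly larger than $p$, then the heights are $q-t$, $2p-t$ and $t-p$, the last belonging to the longest cylinder. So the path enters a chamber of type $\{q-p,p\}$ through its lower end. The case $q<p$ is symmetric.
\item[(c)] If $p=q=1$ and $t$ is slightly larger than $1$, then the heights are $t-1$, $t-1$ and $2-t$, the last belonging to the longest cylinder. So the path enters a chamber of type $\{1,1\}$ through its upper end.
\end{enumerate}

Extend the given path slightly so that it ends in a chamber. If it is heading down, turn around using (a). Applying (b) repeatedly, we reach a chamber $E$ of type $\{1,1\}$, heading up. Cross into a chamber $E'$ by (c), go down $E'$, turn around by (a), and go back up. Then return to $E$ along the crossing (c) in reverse, go down $E$, and turn around by (a). We are again heading up $E$, so we can close up the path and repeat it forever.
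\end{proof}

\begin{lemma}[A good family]\label{lem:family}
There is a closed connected surface $B$ and a smooth map $\beta\colon B\to\T$ with the following properties, where $B^\circ=\beta^{-1}(\T^\circ)$.
\begin{enumerate}
\item The set $B\setminus B^\circ$ is finite. Near each of its points there are a complex coordinate $\varepsilon$ on $B$, and a coordinate $z$ on the fibers near the double zero, in which $\omega=(z^2-\varepsilon)\,dz$.
\item Every critical point of $\theta\circ\beta$ on $B^\circ$ is a nondegenerate saddle with non-integral value.
\item Some fiber $C_0$ over $B^\circ$ contains five arcs from $z_1$ to $z_2$ that have disjoint interiors and cut $C_0$ into a disk. Each of them is carried, along some path in $B^\circ$, to the short segment between the zeros $\pm\sqrt\varepsilon$ near a point as in \textup{(1)}.
\end{enumerate}
\end{lemma}

\begin{proof}
Glue the opposite sides of a regular decagon by translations. The result has genus two and two simple zeros. The five sides join the two zeros, are pairwise non-parallel, and are strictly shorter than all other saddle connections. These properties survive small perturbations. So after perturbing, rescaling and marking we get such a surface $C_0$ in $\T^\circ$.

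Each side $e$ can be collapsed without changing the absolute periods. Besides $e$, one other straight segment leaves $z_1$ with the same direction and length. It meets no further zero, since no other saddle connection is parallel to $e$ and at most as long. Slit along initial pieces of these two segments and reglue crosswise. As the pieces grow, $z_1$ moves along $e$ until it merges with $z_2$. This is the inverse of breaking up a double zero \cite[Section~8]{EMZ03}. So the end of this path in $\T$ lies in the family $(z^2-\varepsilon)\,dz$ of deformations of the limiting form that preserve absolute periods.

We now have five paths leading from $C_0$ to five small $\varepsilon$-disks. Thicken their union to a disk mapping to $\T$, with only the five centers going outside $\T^\circ$, and double it along its boundary. Perturb the map away from the centers so that it is smooth and $\theta\circ\beta$ has only nondegenerate critical points, with non-integral values. Near a center $\theta=\pm\frac43\im\varepsilon^{3/2}$, which has no critical points for $\varepsilon\ne0$. This achieves (1) and (3). It remains to remove the finitely many local extrema, which we do in the spirit of Calabi \cite{Cal69}.

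Near an extremum, choose the sign of $\theta$ so that it is a maximum, and use $\theta$ as one of the coordinates on $\T^\circ$. Deform $\beta$, without changing $\theta\circ\beta$, so that the other coordinates are constant near the maximum. Then $\beta$ maps a small disk around the maximum onto a transverse segment. By Lemma~\ref{lem:recurrence} this segment continues upward to an eventually periodic transverse ray, which we view as a lasso whose tail merges smoothly into its loop.

Take a pair of pants with a height function that has one saddle, merging two lower boundary circles into an upper one. Glue the upper circle to one of the lower circles. The result is a one-holed torus whose Reeb graph is a lasso. Map it to $\T^\circ$ through its Reeb graph, placing the saddle at a non-integral value of $\theta$ on the periodic part of the ray, and substitute it for the small disk. This trades the maximum for a saddle. The paths in (3) can be chosen to avoid these disks.
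\end{proof}

\subsection{Morse theory}

Let $\fam\to B$ be the family of Riemann surfaces pulled back by $\beta$, and let $Z\subset\fam$ be the zero set of $\omega$. By Lemma~\ref{lem:family}(1), $\omega$ vanishes transversally along $Z$, so $Z$ is a smooth branched double cover of $B$. Let $U\to\fam$ be the circle bundle of directions tangent to the fibers. The upward direction of the translation structure defines a section $\upsilon\colon\fam\setminus Z\to U$.

\begin{lemma}[The zero locus]\label{lem:zeros}
The map $\upsilon$ induces an isomorphism on fundamental groups.
\end{lemma}

\begin{proof}
Both groups map onto $\pi_1(\fam)$. For $U$ the kernel is generated by the fiber circle. This has infinite order, as it does in the universal family over the aspherical space $\T$. For $\fam\setminus Z$ the kernel is normally generated by the meridians $\mu_1$ and $\mu_2$ of the two zeros of $C_0$. The map $\upsilon$ sends each of these to a generator of the fiber, since a saddle has index $-1$. So it suffices to show that the second kernel is generated by $\mu_1$.

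Over $B^\circ$ the space $\fam\setminus Z$ is a fiber bundle, and removing the other fibers is surjective on $\pi_1$. So the kernel is generated by the conjugates of $\mu_1$ and $\mu_2$ under $\pi_1(C_0\setminus\{z_1,z_2\})$. The local model $\{z^2\ne\varepsilon\}$ has cyclic fundamental group. Hence, for each of the five arcs in Lemma~\ref{lem:family}(3), the meridians at its two ends become equal in $\pi_1(\fam\setminus Z)$ when they are connected along that arc.

Since the arcs cut $C_0$ into a disk, $\pi_1(C_0\setminus\{z_1,z_2\})$ is carried by the arcs and two small circles around the zeros. So it is generated by $\mu_1$, by $\mu_2$ based along the first arc, and by four loops that go out along the first arc and return along another. The first arc gives the relation $\mu_1=\mu_2$. Each other arc then shows that the corresponding loop commutes with $\mu_1$. Thus all the conjugates equal $\mu_1$.
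\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:character}]
We begin with (2), taking $\Psi=\pi_1(B)$. Let $M$ be the real oriented blow-up of $\fam\times_B\fam$ along the diagonal. It is a compact $6$-manifold with boundary $U$ and fundamental group $\G_\Psi$. The smooth function
\[
f\colon M\to\R/\Z,\qquad f(p_+,p_-)=\im\int_{p_-}^{p_+}\omega
\]
induces $\pm y\circ\alpha$ on $\pi_1$ and vanishes on the boundary. At an interior critical point, $p_+$ and $p_-$ are the two zeros of a fiber over a critical point of $\theta\circ\beta$. The Hessian has signature $(2,2)$ along the fiber, and by Lemma~\ref{lem:family}(2) signature $(1,1)$ along the locus of such pairs of zeros. So all interior critical points are nondegenerate, of index $3$, with nonzero value.

Lift $f$ to a proper function $\widetilde f\colon\widetilde M\to\R$ on the infinite cyclic cover. There is one copy of $U$ at each integer level. Write $\widetilde M[a,c]$ for $\widetilde f^{-1}[a,c]$, and similarly for other intervals. We claim that for non-integral regular values $a<a'<c$ the inclusion $\widetilde M[a',c]\to\widetilde M[a,c]$ is a bijection on $\pi_0$ and an isomorphism on $\pi_1$. Passing an interior critical value only attaches $3$-cells. So it suffices to treat $a=-\eta$ and $a'=\eta$ with $\eta>0$ small.

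Near the boundary component $U$ at level $0$ we have $\widetilde f=r\cdot h$, where $r$ is the distance to $U$ and $h$ is smooth, with $h(v)=\im\omega(v)$ on unit vectors $v\in U$. Zero is a regular value of $h|_U$. Over $\fam\setminus Z$ one sees this by rotating $v$, and over $Z$ it follows from the transversality of $\omega$. Hence the closure $A$ of $\widetilde M(0,c]$ is a manifold with corners, and
\[
\widetilde M[0,c]=A\cup U,\qquad A\cap U=\{v\in U\mid h(v)\ge0\}.
\]
The intersection is a manifold with boundary whose interior deformation retracts onto $\upsilon(\fam\setminus Z)$. By Lemma~\ref{lem:zeros} and van Kampen's theorem, $A\to\widetilde M[0,c]$ is a bijection on $\pi_0$ and an isomorphism on $\pi_1$.

The function $\widetilde f$ is a proper submersion over $(0,\eta]$ and over $[-\eta,0)$. The first fact shows that $\widetilde M[\eta,c]\subset\widetilde M(0,c]\subset A$ are homotopy equivalences. The second shows that the sets $\widetilde M[-\eta',c]$, for $0<\eta'\le\eta$, are deformation retracts of $\widetilde M[-\eta,c]$. They form a neighborhood basis of $\widetilde M[0,c]$ there, and by the description above $\widetilde M[0,c]$ is a compact absolute neighborhood retract. So $\widetilde M[0,c]\subset\widetilde M[-\eta,c]$ is a homotopy equivalence too. This proves the claim.

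Exchanging $p_+$ and $p_-$ replaces $f$ by $-f$, so the same holds when the upper end $c$ is raised. Therefore $\pi_1(\widetilde M)$ is the fundamental group of a compact manifold $\widetilde M[a,c]$, which proves (2).

For (1), run the same argument with $B$ a single point $C\in\T^\circ$ such that $\theta(C)\notin\Z$. Now the interior critical points have index $2$, and $\upsilon$ is surjective on $\pi_1$, since it sends a meridian to the fiber. So all the inclusions above are bijective on $\pi_0$ and surjective on $\pi_1$, and $\pi_1(\widetilde M)$ is finitely generated.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Fix a primitive class $x\in H_1(S)$. Let $H\le\Mod_3$ be the preimage of $\langle t_x\rangle$, with $\chi\colon H\to\Z$ sending lifts of $t_x$ to $1$. The group $H$ acts on $X^{\le2}$. It acts trivially on $x^\perp$, which contains the class of every curve in every cell.

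If $a$, $b$, $e$ are disjoint curves with $[e]=[a]+[b]$ and $x=p[a]+q[b]$, then the multitwist
\begin{equation}\label{eq:twist}
T(a,b,e)=T_e^{\,pq}\,T_a^{\,p^2-pq}\,T_b^{\,q^2-pq}
\end{equation}
is a lift of $t_x$. This is the identity $pq(a+b)^2+(p^2-pq)a^2+(q^2-pq)b^2=(pa+qb)^2$ in the symmetric square of $H_1(S)$.

\begin{lemma}[Stabilizers of pairs]\label{lem:pairs}
Let $\{a,b\}$ be a vertex of $X^{\le2}$. Let $S'$ be the closed genus two surface obtained from $S$ by cutting along $b$ and capping off, and let $\bar a$ be the isotopy class of $a$ in $S'$.
\begin{enumerate}
\item The stabilizer $H_{a,b}$ of the vertex is locally fibered.
\item The subgroup $H_{\bar a,b}\le H$ of elements that fix $b$, and fix $\bar a$ in $S'$, is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Cutting along $a$ and $b$ and collapsing the boundary circles gives a torus with four marked points, two inputs and two outputs. Let $\Gamma$ have one edge joining the inputs and one joining the outputs. A vertex of $\matcharc(\Gamma)$ determines a curve $e$ that bounds a pair of pants with $a$ and $b$ and has class $[a]+[b]$. Adjacent vertices give disjoint curves. So (1) follows from Lemmas~\ref{lem:torus} and~\ref{lem:commuting}, applied to the elements $T(a,b,e)$.

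For (2), fix one such $T=T(a,b,e)$. In $S'$ the curve $e$ is isotopic to $\bar a$, so $T$ induces a power of the twist about $\bar a$. This commutes with the stabilizer of $\bar a$ in $\I_2$. Hence $T$ normalizes $\K_\Phi\le(\I_3)_b$ for each finitely generated subgroup $\Phi$ of that stabilizer. The group $H_{\bar a,b}$ is the directed union of the groups $\K_\Phi\rtimes\langle T\rangle$, and these are small by Theorem~\ref{thm:stabilizer}.
\end{proof}

\begin{proof}[Proof of Main Theorem]
The group $\Mod_3$ is finitely presented \cite{FM12} and $\I_3$ is finitely generated \cite{Joh83}. By Theorem~\ref{thm:criterion} it suffices to show that $H$ is tame.

We first modify $X^{\le2}$ so as to get rid of the edges of type (3) in Observation~\ref{obs:cells}. For each curve $b$, the edges $\{a,a',b\}$ of this type form a graph. Attach a cone to each of its connected components. The result is still simply connected, by Proposition~\ref{prop:rank2}. Each edge $\{a,a',b\}$ now lies on exactly one new triangle. Push the old $2$-cells off the edge across this triangle, and then delete the open edge and the open triangle. This yields a simply connected $2$-complex $Y$ with an action of $H$. We check the hypotheses of Proposition~\ref{prop:action}.

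\emph{Vertices.} The stabilizer of $\{c\}$ has $T_c$ in its center, so it is tame by Observation~\ref{obs:tame}. The stabilizer of $\{a,b\}$ lies in $H_{\bar a,b}$. So does the stabilizer of the cone point over the component of $\{a,b\}$ in the graph belonging to $b$, because along each edge $\{a,a',b\}$ the curves $a$ and $a'$ are isotopic in $S'$. Both are tame by Lemma~\ref{lem:pairs}(2).

\emph{Edges.} No element of $H$ exchanges the curves of an edge $\{c,c'\}$, since it would exchange their two sides and so act nontrivially on $x^\perp$. The three curves of an edge of type (4) have distinct classes. So these edges are not inverted, and their stabilizers have $T_c$, respectively $T(a,b,e)$, in the center. They are locally fibered by Observation~\ref{obs:tame}. An edge from $\{a,b\}$ to a cone point is not inverted either. Its stabilizer is $H_{a,b}$, which is locally fibered by Lemma~\ref{lem:pairs}(1).

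\emph{$2$-cells.} Every $2$-cell of $Y$ comes from a cell of type (4). The multitwist \eqref{eq:twist} fixes all curves of that cell. Hence it fixes the boundary of the $2$-cell pointwise, including any cone points on it.

Thus $H$ is tame, and $\I_3$ is finitely presented. It is not of type $\FP_3$ because $H_3(\I_3)$ is infinitely generated \cite{Mes92}.
\end{proof}

\end{document}
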